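\documentclass[oneside,11pt]{amsart}
\usepackage{a4wide,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem*{mthm*}{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hol}{\mathcal{H}}
\newcommand{\AHol}{\overline{\mathcal{H}}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\gen}{\mathfrak{g}}
\newcommand{\dbar}{\bar\partial}

\begin{document}

\title{Fermi varieties and their rigidity in higher genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the inverse Floquet problem for Schr\"odinger operators on closed orientable surfaces of genus at least three. A single energy suffices: the complex Fermi variety at $\lambda$ determines the conformal structure and the density $(V-\lambda)\,dA$. Consequently, the Floquet spectrum determines both the metric and the potential. The potential may be complex, and there is no curvature or genericity assumption. In genus two we obtain the same for real analytic data. We first show that, far from the origin, the Fermi variety approximates two crossing hyperplanes, which reveal the period matrix. We then recover the potential from the handle which resolves this crossing.
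\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a closed, connected, orientable surface of genus $\gen$. Let $g$ be a smooth Riemannian metric on $X$ with area density $dA$, and let $V:X\to\C$ be a smooth potential. A class $\omega\in H^1(X,\C)$ assigns a period $\langle\omega,T\rangle$ to each deck transformation $T$ of the universal cover. A function $\psi$ on this cover is an \emph{$\omega$--Bloch function} if $\psi\circ T=\exp\langle\omega,T\rangle\,\psi$ for all $T$. On these functions $-\Delta+V$ has discrete spectrum. The family of these spectra, with multiplicities, indexed by the purely imaginary classes $\omega$, is the \emph{Floquet spectrum} of $(g,V)$. It determines, for each energy $\lambda\in\C$, the \emph{Fermi variety}
\[
\F_\lambda(g,V):=\left\{\omega\in H^1(X,\C):\ -\Delta\psi+V\psi=\lambda\psi\ \text{ for some $\omega$--Bloch function }\psi\neq0\right\}
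\]
(see Lemma \ref{floquet}, and \cite{Ku} for background). The inverse Floquet problem asks whether the Floquet spectrum determines the operator. Its fixed energy version asks how much can be read from one Fermi variety. Our goal here is to answer both questions in higher genus.

These problems have mostly been studied on flat tori. There Eskin, Ralston and Trubowitz \cite{ERT} proved rigidity for certain classes of analytic potentials. Uniqueness fails in general, since sums of one--dimensional potentials can be deformed isospectrally. At a fixed energy it fails more severely, since the Novikov--Veselov flows preserve the Fermi curve \cite{VN,Kr}. Liu \cite{Liu} has obtained rigidity results at a fixed energy for discrete operators. Related inverse problems were treated by Guillemin \cite{Gu} for line bundles over tori and by Rueckriemen \cite{Ru} for quantum graphs.

In higher genus, Guillemin and Kazhdan \cite{GK} showed that the ordinary spectrum determines the potential, provided that the metric is known, is negatively curved and has simple length spectrum. The last condition excludes all hyperbolic surfaces, and Brooks \cite{Br} constructed isospectral potentials in negative curvature. It is also known that, for $V=0$, the Hessian of the lowest Floquet eigenvalue gives the $L^2$--norm on harmonic forms, up to the area \cite{KS,PS}. We are not aware of an earlier uniqueness theorem for potentials which is free of such hypotheses, or which uses only one energy.

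The equation $-\Delta\psi+V\psi=\lambda\psi$ involves only the conformal class of $g$ and the density $(V-\lambda)\,dA$. The following theorem says that the Fermi variety remembers all of this. Conformal maps are allowed to reverse orientation.

\begin{mthm*}
Let $(X,g,V)$ and $(X',g',V')$ be as above, of genus $\gen\geq2$. If $\gen=2$, assume that the metrics and potentials are real analytic. Let $\phi:H^1(X',\Z)\to H^1(X,\Z)$ be an isomorphism, and let $\lambda\in\C$. Then
\begin{equation}\label{hyp}
\phi\left(\F_\lambda(g',V')\right)=\F_\lambda(g,V)
\end{equation}
holds if and only if there is a conformal diffeomorphism $f:X\to X'$ which induces $\phi$ or $-\phi$ and satisfies
\[
f^*\left((V'-\lambda)\,dA'\right)=(V-\lambda)\,dA .
\]
If \eqref{hyp} holds for three different energies, and in particular if the two Floquet spectra correspond under $\phi$, then there is an isometry $f:X\to X'$ with $V'\circ f=V$.
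\end{mthm*}

Section 2 contains background and notation. In Section 3 we estimate integrals against the rapidly oscillating characters attached to distant lattice points. In Section 4 we use these estimates to describe the Fermi variety near such a point by a finite determinant, and we compute its limit. This limit has a double crossing, and in Section 5 we magnify the crossing until the potential becomes visible. Section 6 assembles the proof of the Main Theorem.

\begin{rem*}
1. For smooth data in genus two our result is not complete. We still obtain the conformal map $f$. We also obtain that at each point $f^*((V'-\lambda)\,dA')$ agrees either with $(V-\lambda)\,dA$ or with its image under the hyperelliptic involution. We do not know whether the alternative can change from one region to another.

2. On a fixed hyperbolic surface of genus at least three, the theorem says that one Fermi variety determines $V$, up to the hyperelliptic involution if there is one. Also, in every genus $\gen\ge2$ and for all smooth complex $V$, the equality $\F_\lambda(g,V)=\F_\lambda(g,0)$ forces $V=0$ whenever $\lambda=0$ or $g$ is hyperbolic. On a flat torus this is false even for the whole Floquet spectrum, as the potential $\exp(2\pi ix_1)$ shows \cite{Ga}.

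3. Two ideas are borrowed. The use of a first order system with oscillating coefficients, together with stationary phase at the critical points of a holomorphic function, is due to Bukhgeim \cite{Bu}. It was carried over to Riemann surfaces with boundary by Guillarmou and Tzou \cite{GT}. The picture of sheets joined by small handles comes from the theory of Fermi curves of tori \cite{Kr,FKT}. There the handles measure Fourier coefficients of $V$. In higher genus, holomorphic $1$--forms have zeros, and the handles measure the potential at these zeros.
\end{rem*}

\section{Preliminaries for Fermi varieties}

Orient $X$, so that it becomes a Riemann surface, and let $\Hol$ be its space of holomorphic $1$--forms. We identify $H^1(X,\C)$ with $\Hol\oplus\AHol$. An $\omega$--Bloch function has the form $u\exp\int\omega$ with $u$ a function on $X$, and $\Delta\psi\,dA=2i\partial\dbar\psi$. Hence $\F_\lambda(g,V)=\F(Q)$, where $Q:=(V-\lambda)\,dA/(2i)$ and
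\[
\F(Q):=\left\{a+b\in\Hol\oplus\AHol:\ (\partial+a)(\dbar+b)u=Qu\ \text{ for some }u\neq0\right\}.
\]
Here $(\partial+a)v$ means $\partial v+a\wedge v$. In what follows $Q$ is an arbitrary smooth complex $2$--form. The operator in this definition is elliptic of index zero, and transposition replaces $a+b$ by $-(a+b)$. Also, the character $\exp\langle\omega,\cdot\rangle$ depends only on $\omega$ modulo $2\pi iH^1(X,\Z)$. Therefore
\begin{equation}\label{sym}
\F(Q)=-\F(Q)=\F(Q)+2\pi iH^1(X,\Z).
\end{equation}

\begin{lem}\label{floquet}
If the Floquet spectra of $(g,V)$ and $(g',V')$ correspond under $\phi$, then \eqref{hyp} holds for all $\lambda\in\C$.
\end{lem}

\begin{proof}
Let $A_\omega$ be the operator $-\Delta+V$ conjugated by $\exp\int\omega$, acting on $X$. Fix a ball in $H^1(X,\C)$ centred at $0$. For $\lambda_0$ sufficiently negative, $R_\omega:=(A_\omega-\lambda_0)^{-1}$ exists on this ball and is a holomorphic family of Hilbert--Schmidt operators. The regularized determinant $\det_2(1-(\lambda-\lambda_0)R_\omega)$ is holomorphic in $\omega$, and it vanishes exactly when $\omega\in\F_\lambda(g,V)$. It depends only on the eigenvalues of $A_\omega$ \cite[Chapter 9]{Si}. So the two determinants agree for imaginary $\omega$, and hence on the whole ball.
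\end{proof}

We are given Fermi varieties only as sets. The next lemma lets us pass to limits nevertheless.

\begin{lem}\label{hurwitz}
Let $\Theta_n$ and $\Theta'_n$ be holomorphic functions on a domain in $\C^m$, with the same zero set for each $n$. If they converge locally uniformly to $\Theta\not\equiv0$ and $\Theta'\not\equiv0$, then $\Theta$ and $\Theta'$ have the same zero set.
\end{lem}

\begin{proof}
By Hurwitz's theorem on complex lines, the zeros of $\Theta$ are exactly the limits of sequences of zeros of the $\Theta_n$. The same holds for $\Theta'$.
\end{proof}

We use Torelli's theorem in the following form (see \cite[Theorem 12.1]{Mi}).

\begin{thm*}[Torelli]
Let $X$ and $X'$ be closed Riemann surfaces of genus at least two. Let $\phi:H^1(X',\Z)\to H^1(X,\Z)$ be an isomorphism which preserves the cup product and maps $\Hol'$ onto $\Hol$. Then some biholomorphic map $f:X\to X'$ induces $\phi$ or $-\phi$. This map is unique, up to composition with the hyperelliptic involution if $X$ has one.
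\end{thm*}

Finally, we fix inverses of $\partial$ and $\dbar$. Choose a positive $2$--form $\mu$ with $\int\mu=1$. Let $G$ be the Green operator on $2$--forms, defined by $\partial\dbar GF=F-\mu\int F$ and $\int(GF)\mu=0$. It is symmetric. For a $(1,0)$--form $\varphi$, a $(0,1)$--form $w$ and a $2$--form $F$, put
\[
Kw:=G\partial w,\qquad LF:=\dbar GF,\qquad K^\dagger F:=-\partial GF,\qquad L^\dagger\varphi:=G\dbar\varphi .
\]
Let $\Pi$ be the projection onto $\AHol$ along the $\dbar$--exact forms. Thus $\Pi w=0$ if and only if $\int\varphi\wedge w=0$ for all $\varphi\in\Hol$. We have $K\Pi=0$, $\Pi L=0$, and
\begin{gather}
\dbar Kw=w-\Pi w,\qquad \partial LF=\dbar K^\dagger F=F-\mu\int F,\label{inv}\\
\int F\,Kw=\int K^\dagger F\wedge w,\qquad \int\varphi\wedge LF=\int F\,L^\dagger\varphi .\label{transp}
\end{gather}
These four operators are classical pseudodifferential operators of order $-1$. In particular, they are bounded from $L^1$ to $L^{3/2}$ and from $L^\infty$ to $L^\infty$, and they are compact on $L^{3/2}$. Their compositions with first order differential operators are bounded on $L^{3/2}$.

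\section{Oscillating lattice characters}

Fix a base point $p_0\in X$, and consider the lattice
\[
\Lambda:=\{\delta\in\Hol:\ \delta-\bar\delta\in2\pi iH^1(X,\Z)\}.
\]
For $\delta\in\Lambda$, the function $e_\delta(p):=\exp\int_{p_0}^p(\delta-\bar\delta)$ is well defined on $X$ and has modulus one. Throughout Sections 3, 4 and 5 we fix a form $\gamma\in\Hol$ with simple zeros, and we let $Z$ be the set of its $2\gen-2$ zeros. Such forms make up the complement of a proper algebraic subset of $\Hol$.

\begin{defn}
A \emph{$\gamma$--sequence with phases} $z=(z_p)_{p\in Z}$ consists of points $\gamma_n\in\Lambda$ and real numbers $t_n\to\infty$ such that $\gamma_n-t_n\gamma$ is bounded and $e_{\gamma_n}(p)\to z_p$ for each $p\in Z$.
\end{defn}

\begin{lem}\label{recur}
There is a $\gamma$--sequence with all phases equal to $1$ for which
\[
\gamma_n-\tfrac12t_n(\gamma+\bar\gamma)\to0\quad\text{modulo }2\pi iH^1(X,\Z).
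\]
For two forms on two surfaces, the same numbers $t_n$ can be used.
\end{lem}

\begin{proof}
Fix paths from $p_0$ to the points of $Z$. A one--parameter subgroup of a compact torus returns arbitrarily close to the identity at arbitrarily large times. So there are $t_n\to\infty$ and $\delta_n\in\Lambda$ with $\delta_n-t_n\gamma/2\to0$ and $\exp(t_n\int_{p_0}^p(\gamma-\bar\gamma))\to1$ for all $p\in Z$. Put $\gamma_n:=2\delta_n$. Then $\gamma_n-t_n(\gamma+\bar\gamma)/2=\delta_n-\bar\delta_n+o(1)$. For two surfaces, use the product of the two tori.
\end{proof}

Given a $\gamma$--sequence, we abbreviate $t:=t_n$ and $e:=e_{\gamma_n}$, and all limits refer to $n\to\infty$. Note that
\[
\partial e=e\gamma_n,\qquad \dbar e=-e\bar\gamma_n,\qquad \partial\bar e=-\bar e\gamma_n,\qquad \dbar\bar e=\bar e\bar\gamma_n .
\]
Near $p\in Z$ choose a coordinate $\zeta=\zeta_1+i\zeta_2$ with $\gamma=d(\zeta^2)$. For a $2$--form $F=h\,d\zeta_1\wedge d\zeta_2$ put $[F]_p:=\frac\pi2h(p)$. For a $(1,0)$--form $\varphi$ and a $(0,1)$--form $w$, define
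\[
\Sigma_z(F):=\sum_{p\in Z}z_p[F]_p,\qquad H(\varphi,w):=\Sigma_{\bar z}(\varphi\wedge w).
\]
Both $H(\gamma,\cdot)$ and $H(\cdot,\bar\gamma)$ vanish. We call $z$ \emph{regular} if $H$ is non--degenerate on $\Hol/\C\gamma\times\AHol/\C\bar\gamma$. A holomorphic form which vanishes on $Z$ is a multiple of $\gamma$. Hence for $z=(1,\ldots,1)$ we have $iH(\varphi,\bar\varphi)>0$ whenever $\varphi\in\Hol\setminus\C\gamma$. So this $z$ is regular, and so are all nearby phases.

\begin{prop}\label{osc}
The following hold for every $\gamma$--sequence.
\begin{enumerate}
\item[(a)] For smooth $2$--forms $F_n$ bounded in $C^\infty$, we have
\[
t\int eF_n=\Sigma_z(F_n)+o(1),\qquad t\int\bar eF_n=\Sigma_{\bar z}(F_n)+o(1).
\]
\item[(b)] Let $S$ be one of $K,L,K^\dagger,L^\dagger$, and let $h$ range over a $C^\infty$--bounded set of forms of the appropriate type. Then $\|S(eh)\|_{3/2}=O(t^{-1})$ and $\|S(eh)\|_3=O(t^{-1/2})$. The same holds with $\bar e$ in place of $e$.
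\item[(c)] For smooth $F$, $\varphi$ and $w$, we have
\[
t\int\varphi\wedge\bar e\,L(eF)\to\int\frac{\varphi}{\gamma}\,F,\qquad
t\int\bar e\,K^\dagger(eF)\wedge w\to\int\frac{w}{\bar\gamma}\,F .
\]
\end{enumerate}
\end{prop}

\begin{proof}
For (a) and (b) we use a partition of unity. In a coordinate disc, $e$ is the product of $\exp(t\theta)$ and a factor bounded in $C^\infty$, where $\theta$ is a purely imaginary primitive of $\gamma-\bar\gamma$. Near $p\in Z$ we take $\theta=\zeta^2-\bar\zeta^2=4i\zeta_1\zeta_2$. Away from $Z$ the function $\theta$ has no critical points. So (a) is the stationary phase formula \cite[Theorem 7.7.5]{Ho}.

For (b), absorb the bounded factor into $h$ and regard $h$ as a function in the coordinate. We treat a disc around a point of $Z$. On the other discs a single integration by parts suffices. Write $h=h_0+h_1$, where $h_0=h\chi(t^{1/2}\zeta)$ for a fixed cut--off function $\chi$ equal to $1$ on the unit disc. Then $\|h_0\|_1=O(t^{-1})$, which is sufficient for this part. Put $k_1:=h_1/(2\zeta)$ and $k_2:=(\partial_\zeta k_1)/(2\zeta)$, so that
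\[
\exp(t\theta)h_1=t^{-1}\partial_\zeta\left(\exp(t\theta)k_1\right)-t^{-2}\partial_\zeta\left(\exp(t\theta)k_2\right)+t^{-2}\exp(t\theta)\,\partial_\zeta k_2 .
\]
The functions $k_1$, $k_2$ and $\partial_\zeta k_2$ are supported in $|\zeta|\ge t^{-1/2}$. They are $O(|\zeta|^{-1})$, $O(|\zeta|^{-3})$ and $O(|\zeta|^{-4})$ respectively. Hence
\[
\|k_1\|_{3/2}=O(1),\qquad\|k_2\|_{3/2}=O(t^{5/6}),\qquad\|\partial_\zeta k_2\|_1=O(t).
\]
The mapping properties of $S$ now give the $L^{3/2}$--bound. The $L^3$--bound follows by interpolation with the trivial $L^\infty$--bound. The proof for $\bar e$ is the same.

For (c), note that $t\bar eL(eF)$ is bounded in $L^{3/2}$ by (b), and that $1/|\gamma|\in L^{3/2}$. Forms which vanish near $Z$ are dense in $L^3$. So we may assume $\varphi=h\gamma$ with $h$ smooth. Since $t\gamma\bar e=-\partial\bar e+O(1)$, Stokes' theorem and \eqref{inv} give
\[
t\int h\gamma\wedge\bar eL(eF)=\int\bar e\,\partial\left(hL(eF)\right)+o(1)=\int hF+o(1).
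\]
The second limit follows in the same way, with $w=h\bar\gamma$ and $t\bar\gamma\bar e=\dbar\bar e+O(1)$.
\end{proof}

\section{The limiting Fermi variety in the direction $\gamma$}

Fix $Q$ and a $\gamma$--sequence with regular phases $z$. Let $a\in\Hol$ and $b\in\AHol$. Substituting $v=e(\dbar+b)u$, we see that $\gamma_n+a+b\in\F(Q)$ if and only if the system
\begin{equation}\label{dirac}
(\dbar+b)u-\bar ev=0,\qquad(\partial+a)v-eQu=0
\end{equation}
has a non--zero solution. Here $u$ is a function and $v$ is a $(0,1)$--form.

We relax this system. Let $\mathcal S$ be the space of smooth pairs $(u,v)$ for which the two left hand sides in \eqref{dirac} lie in $\AHol$ and in $\C\mu$ respectively. For any pair $(u,v)$ and any smooth $(1,0)$--form $\varphi$, put
\[
r_\varphi(u,v):=\int\varphi\wedge(\bar ev-bu),\qquad r_0(u,v):=\int(eQu-a\wedge v).
\]
For $(u,v)\in\mathcal S$, the left hand sides in \eqref{dirac} equal $-\Pi(\bar ev-bu)$ and $-r_0(u,v)\mu$. Hence the solutions of \eqref{dirac} are the elements of $\mathcal S$ annihilated by $r_0$ and by all $r_\varphi$ with $\varphi\in\Hol$.

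To parametrize $\mathcal S$, consider on $L^{3/2}\oplus L^{3/2}$ the operator
\[
\T(u,v):=\left(K(\bar ev-bu),\ L(eQu-a\wedge v)\right).
\]
By \eqref{inv} and elliptic regularity, a pair lies in $\mathcal S$ if and only if $(1-\T)(u,v)\in\C\times\AHol$. In this case the second component of $(1-\T)(u,v)$ is $\Pi v$.

\begin{lem}\label{grushin}
There is $\varepsilon>0$ such that, for $|a|,|b|<\varepsilon$ and large $n$, the inverse $(1-\T)^{-1}$ exists, is uniformly bounded and is holomorphic in $(a,b)$. Put
\[
U_0:=(1-\T)^{-1}(1,0),\qquad U[w]:=(1-\T)^{-1}(0,w).
\]
Then, in $L^{3/2}$ and uniformly for $w$ in a $C^\infty$--bounded set of $(0,1)$--forms,
\[
U_0=(1,0)+O(t^{-1}),\qquad U[w]=(0,w_a)+O(t^{-1}),
\]
where $w_a=w+O(|a|)$ is the solution of $w_a+L(a\wedge w_a)=w$.
\end{lem}

\begin{proof}
By Proposition \ref{osc}(b), the uniformly bounded operators $K\bar e$ and $LeQ$ tend to zero strongly. As $K$ and $L$ are compact, $K\bar eL$ and $LeQK$ tend to zero in norm. Therefore $\|\T^2\|\le o(1)+O(\varepsilon)$, which gives the first assertion. Since $Kb=0$, we have
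\[
(1-\T)(1,0)=(1,-L(eQ)),\qquad(1-\T)(0,w_a)=(-K(\bar ew_a),w).
\]
The forms $w_a$ are bounded in $C^\infty$ by elliptic regularity. Now apply Proposition \ref{osc}(b) once more.
\end{proof}

Thus $\mathcal S$ has dimension $\gen+1$, and it is spanned by $U_0$ and the $U[w]$ with $w\in\AHol$. We require more precise information when $a$ and $b$ are of order $1/t$. For $\hat a\in\Hol$ and $\hat b\in\AHol$, put
\begin{equation}\label{CD}
F_1:=\gamma\wedge\hat b-Q,\quad F_2:=\hat a\wedge\bar\gamma-Q,\quad
C(\varphi):=\int\frac\varphi\gamma\,F_1,\quad D(w):=\int\frac w{\bar\gamma}\,F_2 .
\end{equation}

\begin{lem}\label{entries}
Let $a=\hat a/t$ and $b=\hat b/t$. Then, locally uniformly in $(\hat a,\hat b)$ and uniformly for $\varphi$ and $w$ in $C^\infty$--bounded sets,
\begin{align*}
t\,r_0(U_0)&\to\Sigma_z(Q), & t\,r_0(U[w])&\to-D(w),\\
t\,r_\varphi(U_0)&\to-C(\varphi), & t\,r_\varphi(U[w])&\to H(\varphi,w).
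\end{align*}
\end{lem}

\begin{proof}
Since $C^\infty$--bounded sets are precompact in $L^3$, the limits in Proposition \ref{osc}(c) are uniform in $\varphi$ and $w$. By Proposition \ref{osc}(b) and H\"older's inequality, pairing $K^\dagger(eQ)$ or $L^\dagger(\bar e\varphi)$ with a form of $L^{3/2}$--norm $O(t^{-1})$ gives $O(t^{-3/2})$. We combine this with \eqref{transp} and Lemma \ref{grushin}.

Let $(u,v)=U_0$. Then $u-1=K(\bar ev-bu)$ and $v=L(eQu-a\wedge v)$, and both are $O(t^{-1})$. Hence
\begin{align*}
r_0(U_0)&=\int eQ+\int K^\dagger(eQ)\wedge(\bar ev-bu)-\int a\wedge v=\int eQ+O(t^{-3/2}),\\
r_\varphi(U_0)&=\int\varphi\wedge\bar eL(eQ)+\int\left(eQ(u-1)-a\wedge v\right)L^\dagger(\bar e\varphi)-\int\varphi\wedge bu\\
&=\int\varphi\wedge\bar eL(eQ)-\int\varphi\wedge b+O(t^{-3/2}).
\end{align*}
Let $(u,v)=U[w]$. Then $u=K(\bar ev-bu)$ and $v-w=L(eQu-a\wedge v)$, and both are $O(t^{-1})$. Hence
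\begin{align*}
r_0(U[w])&=\int K^\dagger(eQ)\wedge(\bar ev-bu)-\int a\wedge v=\int\bar eK^\dagger(eQ)\wedge w-\int a\wedge w+O(t^{-3/2}),\\
r_\varphi(U[w])&=\int\bar e\,\varphi\wedge w+\int(eQu-a\wedge v)L^\dagger(\bar e\varphi)-\int\varphi\wedge bu=\int\bar e\,\varphi\wedge w+O(t^{-3/2}).
\end{align*}
The four limits now follow from parts (a) and (c) of Proposition \ref{osc}.
\end{proof}

We can now describe the Fermi variety near $\gamma_n$. We write $\cup$ for the cup product, with values in $\C$.

\begin{prop}\label{cross}
On a fixed ball around $0$ in $H^1(X,\C)$ there are, for large $n$, uniformly bounded holomorphic functions $\Theta_n$ whose zero sets are $\F(Q)-\gamma_n$. Each subsequential limit $\Theta$ satisfies
\[
\Theta(\omega)=c\,(\gamma\cup\omega)(\bar\gamma\cup\omega)+O(|\omega|^3)\quad\text{with }c\neq0 .
\]
\end{prop}

\begin{proof}
Write $\omega=a+b$, and choose a basis $\varphi_1=\gamma,\varphi_2,\ldots,\varphi_\gen$ of $\Hol$. Evaluate the functionals $r_{\varphi_1},\ldots,r_{\varphi_\gen},r_0$ on the basis $U_0,U[\bar\varphi_1],\ldots,U[\bar\varphi_\gen]$ of $\mathcal S$. Multiply the first $\gen$ rows by $t$ and the first column by $1/t$, and let $\Theta_n$ be the determinant of the resulting matrix. Its zero set is as claimed. By Lemma \ref{grushin} and Proposition \ref{osc}(a), this matrix is
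\[
\begin{pmatrix}-\int\varphi_j\wedge b+O(t^{-1})&t\,r_{\varphi_j}(U[\bar\varphi_k])\\[2pt]
O(t^{-2})&-\int a\wedge(\bar\varphi_k)_a+O(t^{-1})\end{pmatrix},
\]
and its upper right block is uniformly bounded. By Montel's theorem we may assume that this block converges. By Lemma \ref{entries}, the value of the limit at $\omega=0$ is $(H(\varphi_j,\bar\varphi_k))_{j,k}$. The first row and column of this matrix vanish, and the complementary minor is non--zero because $z$ is regular. So the Taylor series of $\Theta$ starts with a non--zero multiple of $\int\gamma\wedge b\cdot\int a\wedge\bar\gamma$.
\end{proof}

\section{Handles and the potential}

We keep the notation of Section 4. In this section $a=\hat a/t$ and $b=\hat b/t$, with $(\hat a,\hat b)$ in an arbitrary fixed bounded set. Note that $C(\gamma)=\int F_1$ and $D(\bar\gamma)=\int F_2$. So if these two integrals vanish, then $C\in(\Hol/\C\gamma)^*$ and $D\in(\AHol/\C\bar\gamma)^*$.

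\begin{prop}\label{handle}
There are non--degenerate bilinear forms $B_1$ and $B_2$ on $(\Hol/\C\gamma)^*\times(\AHol/\C\bar\gamma)^*$, depending only on $\gamma$ and $z$, with the following property. If $\F(Q)=\F(Q')$, then $\int Q=\int Q'$. Moreover, for every $(\hat a,\hat b)$ with $\int F_1=\int F_2=0$, the number
\[
\kappa:=\left(\Sigma_{\bar z}(Q)+B_1(C,D)\right)\left(\Sigma_z(Q)-B_2(C,D)\right)
\]
is unchanged when $Q$ is replaced by $Q'$, here and in \eqref{CD}.
\end{prop}

\begin{proof}
The form $H$ degenerates in the direction of $\gamma$. We therefore begin by replacing the corresponding row and column of our matrix. Put
\[
F_{1,n}:=(\gamma_n+a)\wedge b-Q,\qquad F_{2,n}:=a\wedge(\bar\gamma_n+b)-Q,
\]
so that $F_{j,n}=F_j+O(t^{-1})$ in $C^\infty$. Fix a complement $\Hol_0$ of $\C\gamma$ in $\Hol$. For large $n$ it is also a complement of $\C(\gamma_n+a)$ and of $\C(\gamma_n+\bar b)$.

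The new row is $r_*(u,v):=\int F_{1,n}u$. For $(u,v)\in\mathcal S$, Stokes' theorem gives
\[
\int(\gamma_n+a)\wedge\bar ev=\int\bar e\,(\partial+a)v=\int Qu-r_0(u,v)\int\bar e\mu .
\]
Thus $r_*=-r_{\gamma_n+a}-r_0\int\bar e\mu$ on $\mathcal S$. So the solutions of \eqref{dirac} are the elements of $\mathcal S$ annihilated by $r_*$, by $r_0$ and by the $r_\varphi$ with $\varphi\in\Hol_0$.

The new column is
\[
U_*:=(\bar e,\ \bar\gamma_n+b)-U[LF_{2,n}].
\]
For the pair $(\bar e,\bar\gamma_n+b)$, the left hand sides in \eqref{dirac} are exactly $0$ and $F_{2,n}$. For $U[LF_{2,n}]$ they lie in $\AHol$ and in $F_{2,n}+\C\mu$. Hence $U_*\in\mathcal S$. The harmonic part of its second component is $\bar\gamma_n+b$. So $U_0$, $U_*$ and the $U[w]$, with $w$ running through a basis of $\AHol_0$, form a basis of $\mathcal S$.

Next we compute the new entries. Put $\Phi:=K^\dagger F_1$ and $\Psi:=LF_2$. By \eqref{transp} we have $r_*(U[w])=r_{K^\dagger F_{1,n}}(U[w])$ for every smooth $w$, and so $t\,r_*(U[w])\to H(\Phi,w)$. On the pair $(\bar e,\bar\gamma_n+b)$ the functionals take the values
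\[
r_*=\int\bar eF_{1,n},\qquad r_0=-\int F_{2,n},\qquad r_\varphi=\int\varphi\wedge\dbar\bar e=0\quad(\varphi\in\Hol).
\]
Moreover, $\Sigma_{\bar z}(F_1)=-\Sigma_{\bar z}(Q)$, since $\gamma$ vanishes on $Z$. Lemmas \ref{grushin} and \ref{entries} therefore give the following matrix. Each entry displayed with a factor $t^{-1}$ carries an error $o(t^{-1})$.
\[
\begin{array}{c|ccc}
&U_0&U_*&U[w]\\ \hline
r_*&\int F_1+O(t^{-1})&-t^{-1}\left(\Sigma_{\bar z}(Q)+H(\Phi,\Psi)\right)&t^{-1}H(\Phi,w)\\[3pt]
r_0&t^{-1}\Sigma_z(Q)&-\int F_2+O(t^{-1})&-t^{-1}D(w)\\[3pt]
r_\varphi&-t^{-1}C(\varphi)&-t^{-1}H(\varphi,\Psi)&t^{-1}H(\varphi,w)
\end{array}
\]
Let $H_0$ be the matrix of $H$ on $\Hol_0\times\AHol_0$, which is invertible. We take the Schur complement of the lower right block. It follows that, for large $n$, the point $\gamma_n+a+b$ lies in $\F(Q)$ if and only if
\begin{equation}\label{neck}
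\left(\int F_1+\frac{\sigma_n}t\right)\left(\int F_2+\frac{\tau_n}t\right)-\frac{\kappa_n}{t^2}=0 .
\end{equation}
Here $\sigma_n$, $\tau_n$ and $\kappa_n$ are uniformly bounded holomorphic functions of $(\hat a,\hat b)$, and
\[
\kappa_n\to\left(\Sigma_{\bar z}(Q)+B_1\right)\left(\Sigma_z(Q)-B_2\right),
\]
where
\[
B_1:=H(\Phi,\Psi)-H(\Phi,\cdot)\,H_0^{-1}H(\cdot,\Psi),\qquad B_2:=D\,H_0^{-1}C .
\]

We now check that $B_1$ and $B_2$ have the stated form when $\int F_1=\int F_2=0$. For $B_2$ this is clear. Let $W$ be the direct sum of the $(1,0)$--cotangent lines at the points of $Z$. Let $W_0\subset W$ be the image of $\Hol$, which has dimension $\gen-1$, half that of $W$. The pairing $H$ is diagonal and non--degenerate on $W\times\overline W$. The expression $B_1$ is its Schur complement with respect to $W_0\times\overline W_0$. It is therefore a non--degenerate pairing of the classes of $\Phi$ and $\Psi$ in $W/W_0$ and $\overline W/\overline W_0$.

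It remains to identify these classes with $C$ and $D$. We have $\dbar\Phi=F_1$. By Stokes' theorem, $C(\varphi)$ is then a fixed non--zero multiple of
\[
\sum_{p\in Z}\Phi(p)\varphi(p),
\]
where the values are the coefficients of $d\zeta$ in the coordinates of Section 3. This is a non--degenerate symmetric form on $W$. By the residue theorem it vanishes on $W_0\times W_0$. So it identifies $W/W_0$ with $W_0^*=(\Hol/\C\gamma)^*$, and under this identification the class of $\Phi$ corresponds to $C$. In the same way the class of $\Psi$ corresponds to $D$.

Finally, suppose that $\F(Q)=\F(Q')$. The left hand side of \eqref{neck} converges to
\[
\left(\int\gamma\wedge\hat b-\int Q\right)\left(\int\hat a\wedge\bar\gamma-\int Q\right).
\]
So Lemma \ref{hurwitz} gives $\int Q=\int Q'$. Fix $(\hat a,\hat b)$ with $\int F_1=\int F_2=0$. Choose $a_1\in\Hol$ and $b_1\in\AHol$ with $\int a_1\wedge\bar\gamma=\int\gamma\wedge b_1=1$. By Montel's theorem we may assume that $\sigma_n$ and $\tau_n$ converge, for both $Q$ and $Q'$. Evaluate the left hand side of \eqref{neck} at $(\hat a+ya_1/t,\ \hat b+xb_1/t)$ and multiply by $t^2$. The result converges, locally uniformly in $(x,y)\in\C^2$, to
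\[
(x+\sigma)(y+\tau)-\kappa
\]
for certain constants $\sigma$ and $\tau$. This polynomial has no repeated factor, so its zero set determines $\kappa$. A second application of Lemma \ref{hurwitz} finishes the proof.
\end{proof}

\begin{cor}\label{data}
Suppose that $\F(Q)=\F(Q')$, and let $\gamma\in\Hol$ have simple zeros. Then
\begin{equation}\label{linear}
\int\frac\varphi\gamma\,(Q-Q')=0\quad\text{for all }\varphi\in\Hol .
\end{equation}
Moreover, for every $\gamma$--sequence with regular phases $z$,
\begin{equation}\label{quadratic}
\Sigma_z(Q)\,\Sigma_{\bar z}(Q)=\Sigma_z(Q')\,\Sigma_{\bar z}(Q').
\end{equation}
\end{cor}

\begin{proof}
By Lemma \ref{recur} there is at least one $\gamma$--sequence with regular phases. Take any such sequence. As $(\hat a,\hat b)$ varies subject to $\int F_1=\int F_2=0$, the pair $(C,D)$ takes all values in $(\Hol/\C\gamma)^*\times(\AHol/\C\bar\gamma)^*$. Replacing $Q$ by $Q'$ changes $(C,D)$ into $(C+C_0,D+D_0)$, where
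\[
C_0(\varphi):=\int\frac\varphi\gamma\,(Q-Q'),\qquad D_0(w):=\int\frac w{\bar\gamma}\,(Q-Q').
\]
Proposition \ref{handle} thus gives an identity between two polynomials in $(C,D)$. Compare the terms of degree two in $D$, and then put $C=0$. This gives $B_1(C_0,D)B_2(C_0,D)=0$ for all $D$. One of the two linear factors vanishes identically, and so $C_0=0$ by non--degeneracy. In the same way $D_0=0$. Putting $C=D=0$ now gives \eqref{quadratic}.
\end{proof}

\section{Proof of Main Theorem}

If a map $f$ as in the theorem exists, then \eqref{hyp} follows from conformal invariance and \eqref{sym}. Conversely, assume \eqref{hyp}. We use $\phi$ to identify the two cohomology groups, and we write $\F$ for the common Fermi variety.

\subsection*{The conformal structure}
Each $\xi\in H^1(X,\R)$ can be written uniquely as
\[
\xi=\tfrac12(\gamma+\bar\gamma)=\tfrac12(\gamma'+\bar\gamma')\qquad\text{with }\gamma\in\Hol,\ \gamma'\in\Hol'.
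\]
For a dense set of $\xi$, both $\gamma$ and $\gamma'$ have simple zeros. Fix such a $\xi$, and apply Lemma \ref{recur} to both surfaces with the same $t_n$. By \eqref{sym}, the set $\F-t_n\xi$ differs from each of $\F-\gamma_n$ and $\F-\gamma_n'$ by a translation which tends to zero. Pass to a subsequence along which the functions of Proposition \ref{cross} converge for both surfaces. By Lemma \ref{hurwitz}, the limits $\Theta$ and $\Theta'$ have the same zeros near $0$.

Now apply Lemma \ref{hurwitz} to $s^{-2}\Theta(s\,\cdot)$ and $s^{-2}\Theta'(s\,\cdot)$ as $s\to0$. It shows that the two quadratic terms vanish on the same pair of hyperplanes. Hence the functional $\gamma'\cup'(\cdot)$ is proportional either to $\gamma\cup(\cdot)$ or to $\bar\gamma\cup(\cdot)$. Both alternatives are polynomial conditions on $\xi$, so one of them holds for all $\xi$. After reversing the orientation of $X'$ if necessary, we may assume that it is the first.

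The common kernel of the functionals $\gamma\cup(\cdot)$ with $\gamma\in\Hol$ is $\Hol$, and likewise for $X'$. Therefore $\Hol=\Hol'$, and so $\gamma=\gamma'$ for every $\xi$. The two injective linear maps $\gamma\mapsto\gamma\cup(\cdot)$ and $\gamma\mapsto\gamma\cup'(\cdot)$ on $\Hol$ are proportional at each point. Hence they differ by a constant factor $c$. Since $i\gamma\cup\bar\gamma$ and $i\gamma\cup'\bar\gamma$ are both positive, we have $c>0$. By conjugation, the two cup products differ by the factor $c$ everywhere. Both are unimodular, and so $c=1$.

Torelli's theorem now gives a biholomorphic map $f:X\to X'$ which induces $\pm\phi$. Put
\[
Q:=\frac1{2i}(V-\lambda)\,dA,\qquad Q':=\frac1{2i}f^*\left((V'-\lambda)\,dA'\right).
\]
By \eqref{sym}, we have $\F(Q)=\F(Q')$ on $X$.

\subsection*{The potential modulo the canonical map}
Let $N:=Q-Q'$, regarded as a complex measure. Its total mass is zero by Proposition \ref{handle}. Fix $\varphi\in\Hol$ with simple zeros, and let $\gamma\in\Hol\setminus\C\varphi$. For all but finitely many $s\in\C$, the form $\gamma-s\varphi$ has simple zeros. For these $s$, \eqref{linear} gives
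\[
\int\frac{N}{\gamma/\varphi-s}=0 .
\]
So the Cauchy transform of the image of $N$ under $\gamma/\varphi$ vanishes almost everywhere, and hence this image is zero. It follows that
\[
\int\exp\left(i\operatorname{Re}(\gamma/\varphi)\right)N=0\quad\text{for all }\gamma\in\Hol,
\]
the case $\gamma\in\C\varphi$ being covered by $\int N=0$.

Off the zeros of $\varphi$, let $k:X\to\Hol^*$ be given by $k(p)(\gamma):=(\gamma/\varphi)(p)$. We have shown that the Fourier transform of $k_*N$ vanishes, so $k_*N=0$. The map $k$ is the canonical map of $X$, written in an affine chart. If $X$ is not hyperelliptic, then $k$ is injective, and we conclude that $Q=Q'$. If $X$ has a hyperelliptic involution $\iota$, then the fibres of $k$ are the orbits of $\iota$, and we conclude that $N+\iota^*N=0$.

\subsection*{The hyperelliptic case}
We can now write $Q=E+O$ and $Q'=E+O'$, where $E$ is even and $O,O'$ are odd under $\iota^*$. Choose the base point $p_0$ to be a fixed point of $\iota$. Since $\iota^*=-1$ on $\Hol$, we have $e_\delta\circ\iota=\bar e_\delta$ for all $\delta\in\Lambda$.

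Fix a non--zero $\delta\in\Lambda$. For almost every $(p_1,\ldots,p_{\gen-1})\in X^{\gen-1}$ the following two statements hold.
\begin{itemize}
\item The $2\gen-2$ points $p_j,\iota p_j$ are distinct. Hence they are the simple zeros of some $\gamma\in\Hol$.
\item The powers of $(e_\delta(p_1),\ldots,e_\delta(p_{\gen-1}))$ are dense in the $(\gen-1)$--torus. Indeed, each non--trivial multiplicative relation between these numbers defines a proper real analytic subset of $X^{\gen-1}$.
\end{itemize}
Take a $\gamma$--sequence $(\gamma_n)$ with all phases equal to $1$. For each $m\in\Z$, the sequence $(\gamma_n+m\delta)$ is a $\gamma$--sequence with phases $z_j:=e_\delta(p_j)^m$ at $p_j$ and $\bar z_j$ at $\iota p_j$. Since $[F]_{\iota p}=[\iota^*F]_p$, we have
\[
\Sigma_z(Q)\,\Sigma_{\bar z}(Q)=4\Big(\sum_j[E]_{p_j}\operatorname{Re}z_j\Big)^2+4\Big(\sum_j[O]_{p_j}\operatorname{Im}z_j\Big)^2 .
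\]
All phases near $(1,\ldots,1)$ are regular. So \eqref{quadratic} and density show that the linear forms $\sum_j[O]_{p_j}y_j$ and $\sum_j[O']_{p_j}y_j$ have the same square for all small real $y$. Hence they agree up to sign.

Write $O=h\mu$ and $O'=h'\mu$. We have proved that $(h'(p_j))_j=\pm(h(p_j))_j$ for almost every tuple. If $\gen\geq3$, continuity gives $h(p)h(q)=h'(p)h'(q)$ for all $p,q\in X$, and so $O'=\pm O$. If $\gen=2$, it gives $(h-h')(h+h')=0$, which is the statement in the first remark of the introduction. For real analytic data the forms $O$ and $O'$ are real analytic in holomorphic coordinates, and so $O'=\pm O$ in this case too. Thus $Q'=Q$ or $\iota^*Q'=Q$. In the second case we replace $f$ by $f\circ\iota$. This proves the first assertion of the Main Theorem.

\subsection*{Three energies}
Suppose that \eqref{hyp} holds for three values of $\lambda$. By Lemma \ref{floquet}, this is the case if the Floquet spectra correspond under $\phi$. Conformal maps which induce $\pm\phi$ all have the same effect on orientations, since they have the same effect on the cup product. By Torelli's theorem there are therefore at most two of them. So one map $f$ serves for two different energies. Subtracting the two identities $f^*((V'-\lambda)\,dA')=(V-\lambda)\,dA$, we obtain $f^*dA'=dA$, and then $V'\circ f=V$. A conformal map which preserves area is an isometry. \qed

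\end{document}
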